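\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\Oscr{\mathscr{O}}
\newcommand\Cscr{\mathscr{C}}
\newcommand\M{\mathcal{M}}
\newcommand\I{\mathfrak{i}}
\newcommand\dist{\mathrm{dist}}
\newcommand\Div{\mathrm{div}}
\newcommand\wt{\widetilde}

\begin{document}

\begin{center}
{\bf\LARGE Proper holomorphic maps and minimal surfaces\\[1mm] on one side of a graph}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
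\end{center}

\bigskip

{\small
\noindent{\bf Abstract}\
Let $\Omega\subset\C^n$ $(n\ge3)$ be the domain below a Lipschitz graph of at least logarithmic growth. We prove that holomorphic maps from Stein manifolds of dimension $<n$ to $\Omega$ can be approximated by maps to $\Omega$ which are proper in $\C^n$ if and only if the other side of the graph is pseudoconvex. In $\C^2$ the same holds for bordered Riemann surfaces. We also prove a converse to the halfspace theorem: the domain below a smooth entire graph in $\R^3$ has the analogous property for bordered minimal surfaces if and only if the graph is mean convex and is not a plane. In both settings, logarithmic growth is the threshold for existence. In particular, every open Riemann surface is the conformal type of a properly immersed minimal surface lying below the upper half of a catenoid. This answers questions of Drinovec Drnov\v sek and Forstneri\v c and disproves a conjecture of Meeks.

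\smallskip
\noindent{\bf Keywords}\ Stein manifold, proper holomorphic map, Oka manifold, minimal surface, halfspace theorem

\smallskip
\noindent{\bf MSC (2020):}\ 32H35, 53A10; 32Q56, 32E30, 35J93

\smallskip
}

\section{Introduction}\label{sec:intro}

By the classical work of Remmert, Narasimhan, and Bishop \cite{Remmert,Narasimhan,Bishop}, every holomorphic map from a Stein manifold $X$ to $\C^n$ with $n>\dim X$ is a locally uniform limit of proper ones. Drinovec Drnov\v sek and Forstneri\v c \cite[Problem 1.1]{DF2023} asked in 2023 how much of $\C^n$ is really needed for this.

\begin{problem}\label{prob:main}
Describe the domains $\Omega\subset\C^n$ such that, for Stein manifolds $X$ of dimension $<n$, the maps which are proper into $\C^n$ form a dense subset of the space $\Oscr(X,\Omega)$.
\end{problem}

Their examples are domains below convex graphs. We write points of $\C^n$ as $(z,w)$ with $z\in\C^{n-1}$ and $w=s+\I y$, and also as $(x,y)$ with $x=(z,s)$. Points of $\R^3$ are written as $(x,y)$ with $x\in\R^2$. In either space, a continuous real function $\phi(x)$ determines the sets and the {\em depth function}
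\[
	\Omega_\phi=\{y<\phi(x)\},\qquad E_\phi=\{y\ge\phi(x)\},\qquad u_\phi(x,y)=\phi(x)-y .
\]
It is shown in \cite{DF2023} that $\Omega_\phi$ has the property in Problem \ref{prob:main} when $\phi$ is convex and tends to $+\infty$, and that the same holds for minimal surfaces. Such a function grows at least linearly. It was left open whether sublinear growth is possible, even for a single proper disc in $\C^2$ \cite[Problem 1.5]{DF2023}, and whether there is a proper hyperbolic minimal surface below the upper half of a catenoid.

In this paper we replace convexity by a local condition which is necessary and sufficient, and we find the critical rate of growth. We treat the two settings together. An {\em admissible map} is either a holomorphic map to $V=\C^n$ from a manifold of dimension $<n$, or a conformal minimal immersion from a Riemann surface to $V=\R^3$. A map on a compact set is admissible if it is so on a neighbourhood of the set. Stein manifolds and open Riemann surfaces are taken to be connected.

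\begin{definition}\label{def:PAP}
The domain $\Omega_\phi\subset V$ has the {\em proper approximation property} for a Stein manifold $X$ if, for every compact $\Oscr(X)$-convex set $K\subset X$, each admissible map $f_0:K\to V$ with $f_0(bK)\subset\Omega_\phi$ is a uniform limit on $K$ of admissible maps $f:X\to V$ such that
\begin{equation}\label{eq:goal}
	f(X\setminus\mathring K)\subset\Omega_\phi\quad\text{and}\quad
	u_\phi\circ f\ \text{is an exhaustion function on $X$}.
\end{equation}
It has the {\em bordered approximation property} if, for every compact bordered Riemann surface $\overline X$ with interior $X$ and every compact set $K\subset X$, each admissible map $f_0:\overline X\to V$ with $f_0(\overline X\setminus\mathring K)\subset\Omega_\phi$ is a uniform limit on $K$ of admissible maps $f:X\to V$ satisfying \eqref{eq:goal}.
\end{definition}

A map satisfying \eqref{eq:goal} is proper into $V$. In $\C^n$ we consider continuous functions $\phi$ for which there are constants $a,C,L>0$ with
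\begin{equation}\label{eq:hyp}
	\phi(z,s)\ge a\log^+|z|-C\quad\text{and}\quad |\phi(z,s)-\phi(z,s')|\le L|s-s'| .
\end{equation}
Our first theorem solves Problem \ref{prob:main} for all such graphs when $n\ge3$.

\begin{theorem}\label{th:main}
Let $n\ge3$ and let $\phi$ satisfy \eqref{eq:hyp}. The following are equivalent.
\begin{enumerate}[\rm (a)]
\item The domain $\{y>\phi(x)\}$ is pseudoconvex.
\item $\Omega_\phi$ has the proper approximation property for every Stein manifold $X$ with $\dim X<n$.
\item For some Stein manifold $X$ of dimension $n-1$, the maps which are proper into $\C^n$ are dense in $\Oscr(X,\Omega_\phi)$.
\end{enumerate}
In this case $\Omega_\phi$ is an Oka domain, and the approximating maps in {\rm (b)} may be taken to be immersions if $2\dim X\le n$ and embeddings if $2\dim X<n$.
\end{theorem}

\begin{theorem}\label{th:C2}
Let $n=2$ and let $\phi$ satisfy \eqref{eq:hyp}. Then each of the conditions {\rm (a)} and {\rm (c)} is equivalent to the bordered approximation property of $\Omega_\phi$. If they hold and $\phi-a\log^+|z|$ is bounded for some $a>0$, then {\rm (b)} holds as well, with immersions.
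\end{theorem}

A convex function which tends to $+\infty$ is an increasing limit of Lipschitz functions of the same kind. Hence, for $n\ge3$, Theorem \ref{th:main} contains \cite[Theorem 1.3 and Corollary 1.4]{DF2023}. The following corollary answers both questions in \cite[Problem 1.5]{DF2023}, with the optimal order of growth.

\begin{corollary}\label{cor:log}
Let $n\ge2$.
\begin{enumerate}[\rm (i)]
\item For every $\epsilon>0$ the domain $\{\Im w<\epsilon\log(1+|z|^2)\}$ has the proper approximation property for all Stein manifolds of dimension $<n$.
\item If $\phi$ is continuous and $\limsup_{|x|\to\infty}\phi(x)/\log|x|\le0$, then every closed complex hypersurface of $\C^n$ lying in $\Omega_\phi$ is a union of hyperplanes $w=\mathrm{const}$. In particular, for $n=2$ no proper holomorphic disc $\D\to\C^2$ has its image in $\Omega_\phi$.
\end{enumerate}
\end{corollary}

Before \cite{DF2023}, Forstneri\v c and Ritter \cite{FR} (2014) treated complements of compact convex sets, and Forstneri\v c and Globevnik \cite{FG} (2001) found proper discs in $\C^2$ which avoid certain real cones, or the coordinate axes. We note that the mere existence of a proper disc below a logarithmic graph can be derived from the last result: if $(e^h,g):\D\to\C^2$ is proper, take a vertical translate of $(ge^{-h},-2\I\epsilon h)$. On the side of Oka theory we rely on the theorems of Kusakabe \cite{Kusakabe} and of Forstneri\v c and Wold \cite{FW}. Related Oka domains, namely disc bundles in semipositive line bundles, were studied by Forstneri\v c and Kusakabe \cite{FK}. Sharp thresholds for a different problem, the confinement of holomorphic curves to a cone around a plane, were recently found by Colding and Minicozzi \cite{CM}.

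We now turn to minimal surfaces. By the halfspace theorem of Hoffman and Meeks \cite{HM} (1990), a connected properly immersed minimal surface in $\R^3$ which lies on one side of a plane is itself a plane. We show that among all mean convex entire graphs, planes are the only ones with this property. No growth condition is needed. Write
\[
	\M\phi=\Div\frac{\nabla\phi}{\sqrt{1+|\nabla\phi|^2}} .
\]

\begin{theorem}\label{th:MS}
For a smooth function $\phi:\R^2\to\R$ the following are equivalent.
\begin{enumerate}[\rm (a)]
\item $\M\phi\ge0$ and $\phi$ is not affine.
\item $\Omega_\phi$ has the bordered approximation property.
\item The nonflat connected minimal surfaces which are properly immersed in $\R^3$ and lie in $\Omega_\phi$ have dense union in $\Omega_\phi$.
\end{enumerate}
If these conditions hold and $\phi-a\log^+|x|$ is bounded for some $a>0$, then $\Omega_\phi$ has the proper approximation property for every open Riemann surface.
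\end{theorem}

For rotationally symmetric domains this gives a dichotomy.

\begin{corollary}\label{cor:catenoid}
Let $\varphi:[0,\infty)\to\R$ be continuous and $\Omega=\{y<\varphi(|x|)\}\subset\R^3$. If
\begin{equation}\label{eq:threshold}
	\liminf_{r\to\infty}\frac{\varphi(r)}{\log r}>0,
\end{equation}
then every open Riemann surface admits a proper conformal minimal immersion to $\R^3$ with image in $\Omega$. If \eqref{eq:threshold} fails, then every connected properly immersed minimal surface of $\R^3$ lying in $\Omega$ is a horizontal plane.
\end{corollary}

Condition \eqref{eq:threshold} holds for the upper half of any vertical catenoid, closed up by the disc which spans its neck. So the question on catenoids in \cite[Section 1]{DF2023} has an affirmative answer. Meeks had conjectured the opposite, namely that a properly immersed minimal surface above a negative half catenoid is parabolic (see \cite[Section 1]{AL}). Taking the disc in Corollary \ref{cor:catenoid} and reflecting in a horizontal plane gives a counterexample without boundary. Removing a smaller open disc from it gives one with compact boundary.

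Parabolicity is known for proper minimal surfaces with boundary in a halfspace (Collin, Kusner, Meeks, and Rosenberg \cite{CKMR}), on one side of a graph of growth $|x|^\alpha$ with $\alpha<1$ under a restriction on the Gauss map (L\'opez and P\'erez \cite{LP}), and under suitable two-sided bounds on the height (Neel \cite{Neel}). The first proper minimal disc of hyperbolic type is due to Morales \cite{Morales}. The results closest to Theorem \ref{th:MS}, besides \cite{DF2023}, are those of Alarc\'on and L\'opez \cite{AL} (2012). They realized every conformal type in any wedge of angle $>\pi$, and they constructed hyperbolic examples with nonempty boundary on one side of a certain sublinear graph.

As in \cite{DF2023}, our maps are built by alternating two steps: pushing the image of the boundary of a domain deeper into $\Omega_\phi$, and extending the map to a larger domain. The local tools for pushing are known. They are the peak function method of Hakim \cite{Hakim} and Dor \cite{Dor}, as developed in \cite{DF2010,DF2023}, and the Riemann--Hilbert method of \cite{ADFL}. They move a boundary across a compact region only. In Section \ref{sec:pushing} we show that this suffices if the graph can be bent down by a given amount near infinity, while it hardly moves on a given compact set and keeps its curvature condition. Such bendings are constructed in Section \ref{sec:bending}, by a holomorphic logarithm in $\C^n$ and by a capacity estimate for the prescribed mean curvature equation in $\R^3$. For the extension step in $\C^n$, an exponential shear reduces the Oka property of $\Omega_\phi$ to known theorems. In $\R^3$ there are no such shears, and all planes below a half catenoid are horizontal. In Section \ref{sec:catenoid} we prove a Runge theorem which uses catenoids in place of planes. The proofs are completed in Section \ref{sec:proofs}.

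We do not know whether the two boundedness assumptions, which are used only to pass from bordered to arbitrary open Riemann surfaces in Theorems \ref{th:C2} and \ref{th:MS}, can be omitted.

\section{Pushing a boundary deep below a graph}\label{sec:pushing}

Let $V$ be $\C^n$ $(n\ge2)$ or $\R^3$. A smooth function on a domain in $\R^3$ will be called {\em strongly plurisubharmonic} if its Hessian has positive trace on every $2$-plane. Throughout this section, $D$ is a relatively compact, smoothly bounded, strongly pseudoconvex open set in a Stein manifold $X$, and $K\subset D$ is compact. We assume that $\dim X<n$ if $V=\C^n$, and $\dim X=1$ if $V=\R^3$.

\begin{lemma}\label{lem:cap}
Let $O\subset V$ be a convex domain, and let $\rho_1\le\rho_0$ be smooth strongly plurisubharmonic functions on $O$ with $\partial\rho_j/\partial y<0$. Assume that the closure $\Gamma$ of $\{\rho_1\le0<\rho_0\}$ is a compact subset of $O$. Given $\eta>0$ and an admissible map $f:\bar D\to O$ with $\rho_0\circ f>0$ on $\overline{D\setminus K}$, there is an admissible map $g:\bar D\to O$ such that
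\[
	\rho_1\circ g>0\ \text{on}\ bD,\qquad
	\rho_0\circ g>-\eta\ \text{on}\ \overline{D\setminus K},\qquad
	|g-f|<\eta\ \text{on}\ K.
\]
\end{lemma}

\begin{proof}
The functions $\rho_t=(1-t)\rho_0+t\rho_1$, $t\in[0,1]$, are strongly plurisubharmonic, have no critical points, and are nonincreasing in $t$. Any two of the hypersurfaces $M_t=\{\rho_t=0\}$ meet exactly in $M_0\setminus\omega_0$, where $\omega_0=\{\rho_0=0>\rho_1\}\subset\Gamma$ is open and relatively compact in $M_0$. For $V=\C^n$ these are the hypotheses of \cite[Proposition 2.1 and Remark 2.3]{DF2023}. That result gives $g$, even with $\rho_0\circ g>0$ on $\overline{D\setminus K}$. (Here and below, a map which is only given on $\bar D$ is made admissible on a neighbourhood by Mergelyan approximation.)

Let $V=\R^3$. Choose $r>0$ such that the closed $r$- and $2r$-neighbourhoods $\Gamma'\subset\Gamma''$ of $\Gamma$ lie in $O$. The lifting result \cite[Proposition 3.3]{ADFL} gives for each $t$ a number $\epsilon_t>0$ with the following property. Given an admissible map $f:\bar D\to O$, a continuous function $\epsilon:bD\to[0,\epsilon_t]$ supported in $f^{-1}(\Gamma'')$, a neighbourhood $U$ of $bD$, and $\delta>0$, there is an admissible map $g:\bar D\to O$ with
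\begin{equation}\label{eq:lift}
\begin{aligned}
	\rho_t\circ g&>\rho_t\circ f+\epsilon-\delta\ \text{ on } bD, &\qquad
	|g-f|&<\delta\ \text{ on }\bar D\setminus U,\\
	\rho_t\circ g&>\rho_t\circ f-\delta\ \text{ on }\bar D, &
	|g-f|&<r\ \text{ on }\bar D.
\end{aligned}
\end{equation}
(The lifting is made along discs on which $\rho_t$ grows quadratically, so the displacement is at most a constant times $\sqrt{\epsilon_t}$. We take $\epsilon_t$ so small that this is less than $r$.)

Put $\delta_t=\min\{\epsilon_t/4,\eta/2\}$. Let $I_t$ be an interval around $t$, open in $[0,1]$, such that $|\rho_\tau-\rho_t|<\delta_t$ on $\Gamma''$ for $\tau\in I_t$. Say that $f$ has {\em level} $\tau$ if $\rho_\tau\circ f>0$ on $bD$ and $\rho_0\circ f>-\eta$ on $\overline{D\setminus K}$. By compactness of $[0,1]$ it suffices to show that for $\tau,\tau'\in I_t$, a map $f$ of level $\tau$ can be approximated on $K$ by maps of level $\tau'$.

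Outside $\Gamma$, the condition $\rho_\tau>0$ does not depend on $\tau$. Hence $\rho_t\circ f>0$ on $bD\setminus f^{-1}(\Gamma)$, and $\rho_t\circ f>-\delta_t$ on a neighbourhood $U$ of $bD$ which is disjoint from $K$. Apply \eqref{eq:lift} with $\epsilon=4\delta_t$ on $bD\cap f^{-1}(\Gamma')$ and with a small $\delta<\delta_t$. Let $\xi\in bD$. If $f(\xi)\in\Gamma'$, then $g(\xi)\in\Gamma''$ and $\rho_t(g(\xi))>2\delta_t$, so $\rho_{\tau'}(g(\xi))>0$. On the rest of $bD$ the function $\rho_t\circ f$ has a positive lower bound. For small $\delta$ we thus have there $\rho_t(g(\xi))>0$ and $g(\xi)\notin\Gamma$, and again $\rho_{\tau'}(g(\xi))>0$. Finally, $\rho_0\circ g\ge\rho_t\circ g>-\eta$ on $U$, while off $U$ the map $g$ is as close to $f$ as we wish.
\end{proof}

Let $B$ be an open ball in the $x$-space. We call a smooth function $\psi$ on $\bar B$ {\em strict} if its graph is strongly pseudoconvex as the boundary of $\{y>\psi\}$ (for $V=\C^n$), or if $\M\psi>0$ (for $V=\R^3$). In both cases
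\begin{equation}\label{eq:exp}
	e^{\lambda u_\psi}\ \text{is strongly plurisubharmonic on $\bar B\times\R$ for all large $\lambda$}.
\end{equation}
Indeed, the trace of its Hessian on a complex line, respectively on a $2$-plane, $P$ is a positive multiple of $\mathrm{tr}_P\,\mathrm{Hess}\,u_\psi+\lambda\bigl|du_\psi|_P\bigr|^2$. This expression does not depend on $y$, and its first term is positive where the second one vanishes. So \eqref{eq:exp} follows by compactness.

\begin{definition}\label{def:bendable}
A continuous function $\phi$ is {\em bendable} if for every compact set $Q$ in the $x$-space and all $\epsilon,T>0$ there are an open ball $B\supset Q$ and strict functions $\psi_0,\psi_1$ on $\bar B$ such that
\[
	\psi_0<\phi\ \text{ and }\ \psi_1<\phi-T\ \text{ on }\bar B,\qquad
	\psi_0>\phi-\epsilon\ \text{ on } Q,\qquad
	\psi_0<\psi_1\ \text{ on } bB .
\]
\end{definition}

\begin{proposition}\label{prop:pushing}
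Let $\phi$ be bendable, and let $c<T$ be real numbers. Every admissible map $f:\bar D\to V$ with $u_\phi\circ f>c$ on $\overline{D\setminus K}$ is a uniform limit on $K$ of admissible maps $g:\bar D\to V$ with $u_\phi\circ g>c$ on $\overline{D\setminus K}$ and $u_\phi\circ g>T$ on $bD$.
\end{proposition}

\begin{proof}
After a vertical translation of $f$ we may assume that $c=0$. Apply Definition \ref{def:bendable} with $Q$ the projection of $f(\bar D)$ and $\epsilon$ the minimum of $u_\phi\circ f$ on $\overline{D\setminus K}$. Let $O=B\times\R$ and $\sigma_j=e^{\lambda(\psi_j-y)}$, with $\lambda$ as in \eqref{eq:exp}. For a small $\eta>0$ choose a smooth convex function $\chi$ on $\R$ with $\chi(t)=0$ for $t\le-\eta$ and $\chi(t)=t$ for $t\ge\eta$. Set
\[
	\rho_1=\sigma_1-1,\qquad \rho_0=\rho_1+\chi(\sigma_0-\sigma_1).
\]
Since $0\le\chi'\le1$ and $\chi''\ge0$, both functions are strongly plurisubharmonic and have negative $y$-derivative. Moreover,
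\[
	\max\{\sigma_0,\sigma_1\}\le\rho_0+1\le\max\{\sigma_0,\sigma_1\}+\eta .
\]
In particular, $\rho_0\circ f>0$ on $\overline{D\setminus K}$. On the set $\{\rho_1\le0<\rho_0\}$ we have $\sigma_1\le1$ and $\max\{\sigma_0,\sigma_1\}>1-\eta$, so $y$ is bounded there. Over a neighbourhood of $bB$ we have $\sigma_0\le\vartheta\sigma_1$ for some $\vartheta<1$. A point of the set lying over this neighbourhood would satisfy $\sigma_0-\sigma_1<-(1-\vartheta)(1-\eta)<-\eta$, and hence $\rho_0=\rho_1$, which is absurd. So the set is relatively compact in $O$.

Lemma \ref{lem:cap} now gives a map $g$ close to $f$ on $K$ such that $y<\psi_1<\phi-T$ on $g(bD)$ and
\[
	y<\max\{\psi_0,\psi_1\}-\lambda^{-1}\log(1-2\eta)\quad\text{on } g(\overline{D\setminus K}).
\]
For small $\eta$ the right hand side is less than $\phi$ on $\bar B$.
\end{proof}

\section{Pseudoconvex and mean convex graphs}\label{sec:bending}

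We begin in $\C^n$ with a regularization lemma. A closed set is called polynomially convex if it is exhausted by compact polynomially convex sets.

\begin{lemma}\label{lem:smoothing}
Let $\phi$ be continuous and let $\{y>\phi\}$ be pseudoconvex. For every ball $B$ and $\epsilon>0$ there is a strict function $\psi$ on $\bar B$ with $\phi-\epsilon<\psi<\phi$. The set $E_\phi$ is polynomially convex.
\end{lemma}

\begin{proof}
The function $v=-\log\dist(\cdot,bE_\phi)$ is continuous and plurisubharmonic on $\{y>\phi\}$. It is nonincreasing in $y$, since upward translations map this domain into itself. Choose $c\in\R$ and then $\epsilon'\in(0,\epsilon)$ such that, over $\bar B$, we have $v<c$ on the graph of $\phi+\epsilon$ and $v>c$ on the graph of $\phi+\epsilon'$. Near the compact layer between these graphs, regularize $v$ by convolution and add a small positive multiple of $|z|^2+|w|^2-Ay$, with $A$ large. The new function is smooth and strongly plurisubharmonic, has negative $y$-derivative, and satisfies the same two inequalities. Its level set at $c$ is therefore the graph of a strict function between $\phi$ and $\phi+\epsilon$. Subtracting $\epsilon$ gives $\psi$.

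Let $P\subset\C^n$ be a closed ball, and choose $B$ with $P\subset B\times\R$. By \eqref{eq:exp}, the set $P\cap\{y\ge\psi\}$ is cut out of $P$ by a plurisubharmonic function on a convex neighbourhood, so it is polynomially convex. The intersection of these sets over all $\epsilon$ is $P\cap E_\phi$.
\end{proof}

\begin{proposition}\label{prop:bendC}
If $n\ge2$, $\phi$ satisfies \eqref{eq:hyp}, and $\{y>\phi\}$ is pseudoconvex, then $\phi$ is bendable.
\end{proposition}

\begin{proof}
We may assume that $\phi\ge0$. Let $Q,\epsilon,T$ be given. On the halfplane $y>-T-2$ consider the principal branch of
\[
	h(w)=\log\bigl(T+2+e^{\pi L}-\I w\bigr).
\]
It satisfies $|h'|\le1$ and $L|\Im h|<\pi L/2<\frac12\Re h$. For $0<\delta<1/(1+L)$ set $\Phi(z,w)=(z,w+\I\delta h(w))$. Then
\[
	u_\phi\circ\Phi=\phi(z,s-\delta\Im h)-y-\delta\Re h .
\]
By the Lipschitz condition this function is strictly decreasing in $y$, and
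\begin{equation}\label{eq:Phi}
	u_\phi-\tfrac32\delta\,\Re h\le u_\phi\circ\Phi\le u_\phi-\tfrac12\delta\,\Re h .
\end{equation}
The domain $\{u_\phi<T+1\}$ is pseudoconvex and $\Phi$ is holomorphic on it, so the open set $\{u_\phi<T+1,\ u_\phi\circ\Phi<0\}$ is pseudoconvex. It equals $\{y>\phi_1(x)\}$, where $y=\phi_1(x)$ is the unique zero of $\max\{u_\phi-T-1,\,u_\phi\circ\Phi\}$ on the vertical line over $x$. Thus $\phi_1$ is continuous and $\phi-T-1\le\phi_1<\phi$.

By the first inequality in \eqref{eq:Phi} we can fix $\delta$ so small that $\phi_1>\phi-\epsilon/2$ on $Q$. By \eqref{eq:hyp} we have $|s|+\phi(z,s)\to\infty$ as $|x|\to\infty$, so $\Re h\to+\infty$ along the graph of $\phi-T-1$. The second inequality in \eqref{eq:Phi} then shows that $\phi_1=\phi-T-1$ on the boundary of a large ball $B\supset Q$. Lemma \ref{lem:smoothing} gives strict functions on $\bar B$ with
\[
	\phi_1-\epsilon/2<\psi_0<\phi_1,\qquad \phi-T-1<\psi_1<\phi-T .
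\]
They satisfy Definition \ref{def:bendable}.
\end{proof}

We shall use two criteria for the complement of a closed set $E\subset\C^n$ to be an Oka manifold (see \cite[Chapter 5]{Fbook} for this notion). By Kusakabe \cite[Theorem 1.6]{Kusakabe}, this holds if $E$ is polynomially convex and lies in $\{(z',z'')\in\C^{n-2}\times\C^2:|z''|\le c(1+|z'|)\}$ for some $c>0$. By the main theorem of Forstneri\v c and Wold \cite{FW}, it holds if $n\ge2$ and the closure of $E$ in $\mathbb{CP}^n$ avoids a hyperplane and is polynomially convex in the complement of that hyperplane.

\begin{proposition}\label{prop:Oka}
Let $a>0$. The domain $\Omega_\phi\subset\C^n$ is Oka in each of the following cases:
\begin{enumerate}[\rm (i)]
\item $n\ge3$, $\phi$ is continuous, $\phi\ge a\log^+|z|-C$, and $\{y>\phi\}$ is pseudoconvex;
\item $n=2$ and $\phi=a\log^+|z|$.
\end{enumerate}
\end{proposition}

\begin{proof}
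Let $E$ be the image of $E_\phi$ under the automorphism $(z,w)\mapsto(ze^{\I w/a},w)$ of $\C^n$. In case (i) it is polynomially convex by Lemma \ref{lem:smoothing}, and it lies in $\{|z|\le e^{C/a}\}$. Since $z$ has at least two components, the first criterion applies.

In case (ii) we have $E=\{|z|\le1,\ y\ge0\}$. Its projective closure avoids the line $w=-\I$. In the affine coordinates $(z_1,z_2)=(z,1)/(w+\I)$ on the complement of this line, the closure is
\[
	\bigl\{|z_1|\le|z_2|,\ |2z_2+\I|\le1\bigr\}
	=\bigcap_{t>0}\bigl\{|z_1|\le|z_2-\I t|,\ |2z_2+\I|\le1\bigr\}.
\]
Each set on the right is polynomially convex, because $1/(z_2-\I t)$ is a uniform limit of polynomials on the disc $|2z_2+\I|\le1$. So the second criterion applies.
\end{proof}

We pass to $\R^3$. The idea is to remove a little of the mean curvature of the graph on a fixed compact set. Since the plane is parabolic, an arbitrarily small amount produces a displacement of size $T$ relative to a distant circle. The estimate is in the spirit of the theorem of Collin and Krust \cite{CK} on the growth of the difference of two graphs with equal mean curvature.

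\begin{proposition}\label{prop:bendR}
A smooth nonaffine function $\phi:\R^2\to\R$ with $\M\phi\ge0$ is bendable.
\end{proposition}

\begin{proof}
By Bernstein's theorem, $\M\phi$ does not vanish identically. Choose a smooth function $\beta$ with support in a disc $B_{R_0}=\{|x|<R_0\}$ such that $0\le\beta\le\M\phi$ and $m=\int\beta>0$. For $R>R_0$ and $t\in[0,1]$ consider the problem
\begin{equation}\label{eq:Dirichlet}
	\M v=h_t:=\M\phi-t\beta\ \text{ in } B_R,\qquad v=\phi\ \text{ on } bB_R .
\end{equation}
We claim that it has a solution which is smooth on $\bar B_R$ and depends continuously on $t$. For $t=0$ the solution is $\phi$, and the linearized operator is always invertible. By the continuity method and the estimates in \cite[Chapters 6 and 13]{GT}, it suffices to bound solutions in $\Cscr^1(\bar B_R)$ uniformly in $t$.

For large $A$ the function $\phi+A(R^2-|x|^2)$ is concave on $\bar B_R$. Since $0\le h_t\le\M\phi$, the comparison principle gives $\phi\le v\le\phi+A(R^2-|x|^2)$. This bounds $v$, and it bounds $\nabla v$ on $bB_R$. Let $\Sigma$ be the graph of $v$, $\mathrm{II}$ its second fundamental form, and $\nu=(1+|\nabla v|^2)^{-1/2}$. Then
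\[
	\Delta_\Sigma\, y=h_t\nu\ge0,\qquad |\nabla_\Sigma\, y|^2=1-\nu^2,\qquad
	\Delta_\Sigma\,\nu=-|\mathrm{II}|^2\nu-\nabla_\Sigma h_t\cdot\nabla_\Sigma\, y\le|\nabla h_t|\,\nu .
\]
At an interior maximum of $e^{\lambda y}/\nu$ we therefore have $\lambda^2(1-\nu^2)\le|\nabla h_t|$. For a large fixed $\lambda$ this forces $\nu\ge1/2$ at that point. Hence $1/\nu$ is bounded on $\bar B_R$, and the claim follows.

The function $\xi=v-\phi\ge0$ vanishes on $bB_R$ and solves $-\Div(P\nabla\xi)=t\beta$. Here $P$ is the mean value of the Hessian of $p\mapsto\sqrt{1+|p|^2}$ along the segment from $\nabla\phi$ to $\nabla v$, so it is symmetric and $0<P\le\mathrm{Id}$. Testing the equation with $\xi$ gives
\begin{equation}\label{eq:energy}
	\mathcal E:=\int_{B_R}P\nabla\xi\cdot\nabla\xi\le tm\max\xi .
\end{equation}
Next we test it with $\min\{1,\log(R/|x|)/\log(R/R_0)\}$, whose Dirichlet integral is $\gamma_R=2\pi/\log(R/R_0)$. The Cauchy--Schwarz inequality gives $(tm)^2\le\gamma_R\,\mathcal E$, and hence
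\begin{equation}\label{eq:capacity}
	tm\le\gamma_R\max\xi .
\end{equation}

Let $Q,\epsilon,T$ be given and put $T'=T+2$. For large $R$, \eqref{eq:capacity} shows that $\max\xi>T'$ when $t=1$. So there is a value of $t$ for which $\max\xi=T'$. Denote the corresponding functions by $v_R$ and $\xi_R$. By \eqref{eq:energy} and \eqref{eq:capacity} their energy is at most $\gamma_RT'^2$, which tends to $0$ as $R\to\infty$.

Since $\phi\le v_R\le\phi+T'$, the interior gradient estimate \cite[Theorem 16.5]{GT} bounds $\nabla v_R$ on each compact set, independently of large $R$. On such a set $P$ is then uniformly positive. Thus the functions $\xi_R$ are locally equi-Lipschitz and $\nabla\xi_R\to0$ in $L^2_{\rm loc}$, so all their limits are constant. By the maximum principle, $\xi_R$ takes the value $T'$ on the support of $\beta$. Hence $\xi_R\to T'$ locally uniformly. For a large disc $B=B_R\supset Q$, the function $\psi=v_R-T'$ therefore satisfies
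\[
	\M\psi\ge0\ \text{ and }\ \psi\le\phi\ \text{ on }\bar B,\qquad
	\psi>\phi-\epsilon/2\ \text{ on } Q,\qquad \psi=\phi-T-2\ \text{ on } bB .
\]
The pair $\psi-\epsilon/2$, $\phi-T-1$ satisfies the inequalities in Definition \ref{def:bendable}. For large $\lambda$, the linearization of $\M$ at either function is positive on $e^{\lambda x_1}$ throughout $\bar B$. Adding a small positive multiple of $e^{\lambda x_1}$ makes both functions strict.
\end{proof}

\section{Extending minimal surfaces along catenoids}\label{sec:catenoid}

In this section $X$ is an open Riemann surface and $u(x,y)=\log^+|x|-y$.

\begin{proposition}\label{prop:Runge}
Let $D\Subset D'\Subset X$ be nonempty smoothly bounded open sets with $\Oscr(X)$-convex closures. Every conformal minimal immersion $f:\bar D\to\R^3$ with $u\circ f>0$ on $bD$ is a uniform limit on $\bar D$ of conformal minimal immersions $g:\bar D'\to\R^3$ with $u\circ g>-3$ on $\bar D'\setminus D$.
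\end{proposition}

We first extend $f$ with no control of the image on a finite collection of discs, as in Alarc\'on and L\'opez \cite{AL}. On each disc we then add a rapidly oscillating term to the spinors of $f$, an idea from the Riemann--Hilbert method of Alarc\'on and Forstneri\v c \cite{AF}. Here the term is exponentially large, and it is combined with a twist of the Gauss map. As a result, the new surface follows a catenoid wherever it rises above a fixed height.

We use the following form of Mergelyan's theorem \cite[Theorem 3.6.1]{AFL}. Let $S$ be an $\Oscr(X)$-convex union of $\bar D$ and finitely many disjoint smooth arcs which meet $\bar D$ only at endpoints, and transversely. If $f$ is extended smoothly to $S$ so as to immerse each arc, then the extension is a $\Cscr^1(S)$ limit of nonflat conformal minimal immersions $X\to\R^3$.

\begin{proof}[Proof of Proposition \ref{prop:Runge}]
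{\em Step 1: preparations.}
Choose a connected smoothly bounded domain $Y$ with $D'\Subset Y\Subset X$ and $\Oscr(X)$-convex closure. Attach arcs in $Y$ to $\bar D$ so as to obtain a deformation retract of $\overline Y$. Extend $f$ over them with values in the connected set $\{u>0\}$, apply Mergelyan's theorem, and replace $D$ by a thin neighbourhood of this retract. In this way we may assume that $\overline Y\setminus D$ is a union of annuli. From now on, $\bar D'$ is just a compact subset of $Y$.

Cut each annulus into at least three open discs by disjoint arcs from $bD$ to $bY$, and let $S$ be the union of $\bar D$ and these arcs. The boundary of each disc $\Delta$ consists of an arc $\alpha\subset S$ and an arc in $bY$. Take the subdivision fine, extend $f$ by mapping the cuts to short arcs, and apply Mergelyan's theorem again. We may then assume that $f$ is a nonflat conformal minimal immersion on $X$ and that $u\circ f>0$ on each $\alpha$. The curves $f|_\alpha$ lie in a fixed bounded set and are as short as we wish.

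Write $f=(Z,y)$ with $Z:X\to\C=\R^2$. The spinor form of the Weierstrass representation gives a nowhere vanishing holomorphic $1$-form $\theta$ and functions $p,q\in\Oscr(X)$ without common zeros such that
\begin{equation}\label{eq:spinor}
	dZ=p^2\theta-\overline{q^2\theta},\qquad dy=\Re(2pq\,\theta).
\end{equation}
The induced length element is $(|p|^2+|q|^2)|\theta|$, and $p/q$ is nonconstant. Conversely, any pair without common zeros for which the forms in \eqref{eq:spinor} are exact defines a conformal minimal immersion.

The following choices are made on each disc $\Delta$ separately. Pick a point $\xi\in\alpha$. Let $H$ be a primitive of $2pq\,\theta$ on $\bar\Delta$ with $e^{H(\xi)}=Z(\xi)$ if $|Z(\xi)|\ge1$, and $H(\xi)=0$ otherwise. Then $\Re H-y$ is the positive constant $u(f(\xi))$. Set
\[
	W=Z-e^H-\tfrac14e^{-\overline H}.
\]
This function measures the horizontal deviation of $f$ from a vertical catenoid. We have $|W(\xi)|\le9/4$, and $|dH|$ is at most the induced length element. Since $f|_\alpha$ is short, we may assume that $|W|<3$ on $\alpha$.

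Let $\zeta$ map $\Delta$ conformally onto the half disc $\{|\zeta|<1,\ \Re\zeta>0\}$, so that its homeomorphic extension sends $\alpha$ onto the diameter. Choose $\tau\in(0,\frac1{10})$ and $\frac12<r<r'<1$ such that
\begin{equation}\label{eq:tau}
	|W|<3\ \text{ and }\ u\circ f>0\ \text{ on }\bar\Delta\cap\{\Re\zeta\le4\tau\},
	\qquad \bar D'\cap\Delta\subset\{|\zeta|\le r\}.
\end{equation}
Define compact subsets of $\Delta$ by
\[
	Q=\{|\zeta|\le r,\ \Re\zeta\ge\tau\}\subset Q'=\{|\zeta|\le r',\ \Re\zeta\ge\tau\}.
\]
Let $U\supset\bar D$ be the connected open set obtained from $Y$ by removing $\{\Re\zeta\ge2\tau\}$ from every $\Delta$.

\smallskip
{\em Step 2: the new immersion.}
Let $N$ be a large integer. All limits below are locally uniform and are taken as $N\to\infty$. On $\Delta$ define holomorphic functions $k$ and $\kappa$ by
\[
	k=e^{N(\zeta-3\tau)},\qquad 2\kappa^2\theta=dk .
\]
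Then $\kappa\to0$ on $U\cap\Delta$. If $U_1$ is the union of the discs $\Delta$, the difference map $\Oscr(U)\oplus\Oscr(U_1)\to\Oscr(U\cap U_1)$ is onto because $Y=U\cup U_1$ is Stein. By the open mapping theorem, null sequences lift to null sequences. We thus obtain $p_1,q_1\in\Oscr(Y)$ with $(p_1,q_1)\to(p,q)$ on $U$ and
\begin{equation}\label{eq:p1q1}
	p_1=p+\sqrt2\,e^{H/2}\kappa+o(1),\qquad
	q_1=q+\tfrac1{\sqrt2}\,e^{-H/2}\kappa+o(1)\qquad\text{on each }\Delta .
\end{equation}
By adding to $p_1$ generic constants which tend to $0$, we ensure that $p_1$ and $q_1$ have no common zeros.

Choose a basis $C_1,\ldots,C_l$ of $H_1(Y,\mathbb Z)$ consisting of loops in $D$ whose union is $\Oscr(Y)$-convex, such that each loop contains an arc disjoint from the others. The linear maps
\[
	v\mapsto\Bigl(\oint_{C_i}vpq\,\theta\Bigr)_i\in\C^l,\qquad
	v\mapsto\Bigl(\oint_{C_i}vp^2\theta,\ -\oint_{C_i}vq^2\theta\Bigr)_i\in\C^{2l}
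\]
are surjective on $\Oscr(Y)$. Indeed, they are surjective on continuous functions on $\bigcup C_i$ because $p^2/q^2$ is nonconstant on every arc, and Mergelyan's theorem applies. Fix finite dimensional subspaces of $\Oscr(Y)$ on which they are isomorphisms.

The inverse function theorem gives $v_1\to0$ in the first subspace such that, with
\[
	\hat p=e^{v_1}p_1,\qquad \hat q=q_1,
\]
the form $2(\hat p\hat q-pq)\theta$ is exact on $Y$. Let $G\in\Oscr(Y)$ be its primitive which vanishes at a fixed point of $D$. Then $G\to0$ on $U$. In the same way we find $v_2\to0$ in the second subspace such that, with
\[
	\wt p=\hat p\,e^{(G+v_2)/2},\qquad \wt q=\hat q\,e^{-(G+v_2)/2},
\]
the forms $(\wt p^{\,2}-p^2)\theta$ and $(\wt q^{\,2}-q^2)\theta$ are exact. As $\wt p\,\wt q=\hat p\hat q$, the pair $(\wt p,\wt q)$ defines a conformal minimal immersion $g=(\wt Z,\wt y):Y\to\R^3$ with $\wt y=y+\Re G$ and $g\to f$ on $U$. In view of \eqref{eq:tau}, it remains to prove that $u\circ g>-3$ on each $Q$ for large $N$.

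On $\Delta$ put
\[
	\wt H=H+G,\qquad \wt W=\wt Z-e^{\wt H}-\tfrac14\overline{e^{-\wt H}} .
\]
Note that $\wt y<\Re\wt H$. We claim that
\begin{equation}\label{eq:claim}
	|\wt W|\le3+o(1)\,e^{\Re\wt H}\quad\text{on } Q\cap\{\Re\wt H\ge3\}.
\end{equation}
This will finish the proof. At points of $Q$ with $\Re\wt H<3$ we have $u\circ g\ge-\wt y>-3$. At the other points we use that $e^{\wt H}$ and $\overline{e^{-\wt H}}$ have the same argument. So \eqref{eq:claim} gives $|\wt Z|\ge\frac12e^{\Re\wt H}$, and hence $u\circ g>-\log2$.

\smallskip
{\em Step 3: proof of \eqref{eq:claim} where $k$ is bounded.}
All estimates from now on are uniform on $Q'$, and primes on functions denote derivatives in $\zeta$. On $Q'$ the function $|\kappa|^2$ is comparable to $N|k|$. Along the horizontal segment from the line $\Re\zeta=\tau$ to a point $\zeta\in Q'$ we therefore have
\begin{equation}\label{eq:integrals}
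	\int|k|\le\frac{|k(\zeta)|}{N},\qquad
	\int|\kappa|=O\Bigl(\sqrt{|k(\zeta)|/N}\Bigr),\qquad
	\int|\kappa|^2=O(|k(\zeta)|).
\end{equation}
The initial points of these segments lie in a compact subset of $U$. By \eqref{eq:p1q1} we have $G'=e^{v_1}Nk+O(|\kappa|)+o(1)$. Hence
\begin{equation}\label{eq:G}
	G'/N=k+o(1)(1+|k|),\qquad G=k+o(1)(1+|k|).
\end{equation}
Since $d\wt H=2\hat p\hat q\,\theta$, we have $d\wt W=\omega_1-\overline{\omega_2}$, where
\begin{equation}\label{eq:omega}
\begin{aligned}
	\omega_1&=\wt p^{\,2}\theta-d\bigl(e^{\wt H}\bigr)=e^G\hat pJ\,\theta,\\
	\omega_2&=\wt q^{\,2}\theta+\tfrac14d\bigl(e^{-\wt H}\bigr)=-\tfrac12e^{-\wt H-v_2}\hat qJ\,\theta,
\end{aligned}
\qquad J=e^{v_2}\hat p-2e^H\hat q .
\end{equation}
The same formulas with $(p,q,0,0)$ in place of $(\hat p,\hat q,G,v_2)$ give $dW$. The coefficients in \eqref{eq:p1q1} were chosen so that the leading terms in $J$ cancel:
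\[
	J=p-2e^Hq+o(1)(1+|\kappa|).
\]
Fix $\Lambda=20(1+\max_{Q'}|H|)$. On $Q'\cap\{|k|\le\Lambda\}$ we have $e^{\pm G}=1+O(|k|)+o(1)$ by \eqref{eq:G}, and so
\[
	|d\wt W-dW|\le\bigl(O(|k|+|\kappa|)+o(1)(1+|\kappa|^2)\bigr)|d\zeta| .
\]
By \eqref{eq:integrals} it follows that $\wt W=W+o(1)$ on this set. For large $N$ the set lies in $\{\Re\zeta\le4\tau\}$, and \eqref{eq:tau} gives
\begin{equation}\label{eq:regionI}
	|\wt W|<3\quad\text{on } Q'\cap\{|k|\le\Lambda\}.
\end{equation}

\smallskip
{\em Step 4: proof of \eqref{eq:claim} where $k$ is large.}
By \eqref{eq:G} and the choice of $\Lambda$, for large $N$ both $\wt H/k$ and $\wt H'/(Nk)$ are within $1/10$ of $1$ on $Q'\cap\{|k|\ge\Lambda\}$. Take $\zeta_0\in Q$ with $|k(\zeta_0)|>\Lambda$ and $\Re\wt H(\zeta_0)\ge3$, and follow the trajectory of
\[
	\dot\zeta=-N\wt H/\wt H'
\]
from $\zeta_0$. Its velocity is within $1/4$ of $-1$, and along it $\wt H=e^{-Nt}\wt H(\zeta_0)$. The argument of $\wt H$ is constant, so $\arg k=N\Im\zeta$ changes by less than $1$. Hence $|\zeta|\le r+1/N<r'$, and the trajectory stays in $Q'$ until it reaches a point $\zeta_1$ with $|k(\zeta_1)|=\Lambda$. Call this path $\gamma$. It has bounded length, and
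\begin{equation}\label{eq:monotone}
	\bigl|e^{-\wt H}\bigr|\le1\le\bigl|e^{\wt H}\bigr|\le e^{\Re\wt H(\zeta_0)}\quad\text{on }\gamma .
\end{equation}
With $\mu=e^{v_2}\hat p/(2e^H\hat q)$, the forms \eqref{eq:omega} can be written as
\[
	\omega_1=(\mu-1)\,d\bigl(e^{\wt H}\bigr),\qquad
	\omega_2=\tfrac14(1-\mu^{-1})\,d\bigl(e^{-\wt H}\bigr).
\]
By \eqref{eq:p1q1} we have $\mu=e^{v_1+v_2}(1+A_1/\kappa)/(1+A_2/\kappa)$, where the holomorphic functions $A_1,A_2$ and their derivatives are bounded on $Q'$ independently of $N$. On $\gamma$ we have $1/\kappa=O(N^{-1/2})$ and $\kappa'/\kappa=O(N)$. Thus $\mu=1+o(1)$ and $\mu'=o(1)+O(\sqrt{N/|k|})$ there. Since $|d\zeta|\le2|d\Re\zeta|$ on $\gamma$,
\[
	\int_\gamma|d\mu|\le o(1)+O(\sqrt N)\int_0^\infty e^{-Nt/2}\,dt=o(1).
\]
Integrating $\omega_1$ and $\omega_2$ by parts along $\gamma$ and using \eqref{eq:monotone}, we get
\[
	|\wt W(\zeta_0)-\wt W(\zeta_1)|\le o(1)\,e^{\Re\wt H(\zeta_0)},
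\]
uniformly in $\zeta_0$. Together with \eqref{eq:regionI} this proves \eqref{eq:claim}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We need the Oka principle in the following form \cite[Theorem 1.3]{Frecent}.

\begin{theorem}\label{th:Oka}
Let $K$ be a compact $\Oscr(X)$-convex set in a Stein manifold $X$, and let $\Omega\subset\C^n$ be an Oka domain. A continuous map $X\to\C^n$ which is holomorphic near $K$ and sends $X\setminus\mathring K$ into $\Omega$ is a uniform limit on $K$ of holomorphic maps $X\to\C^n$ sending $X\setminus\mathring K$ into $\Omega$.
\end{theorem}

Say that $\phi$ has the {\em extension property} for $X$ if there is a constant $C\ge0$ for which the following holds. Let $D\Subset D'\Subset X$ be nonempty smoothly bounded strongly pseudoconvex open sets with $\Oscr(X)$-convex closures, and let $c\in\R$. Then every admissible map $f:\bar D\to V$ with $u_\phi\circ f>c+C$ on $bD$ is a uniform limit on $\bar D$ of admissible maps $g:\bar D'\to V$ with $u_\phi\circ g>c$ on $\bar D'\setminus D$.

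By vertical translation it suffices to check this for one value of $c$. The property is preserved when a bounded function is added to $\phi$. If $\Omega_\phi\subset\C^n$ is Oka, then it holds with $C=0$ by Theorem \ref{th:Oka}. Indeed, $\Omega_\phi$ is homeomorphic to $\R^{2n}$, so the required continuous extension of $f$ exists by Tietze's theorem.

\begin{lemma}\label{lem:induction}
If $\phi$ is bendable, then $\Omega_\phi$ has the bordered approximation property. If $\phi$ also has the extension property for $X$, then $\Omega_\phi$ has the proper approximation property for $X$. In the latter case, for $V=\C^n$, one can approximate by immersions if $2\dim X\le n$ and by embeddings if $2\dim X<n$.
\end{lemma}

\begin{proof}
Let $K$ and $f_0$ be as in Definition \ref{def:PAP}, with $K\ne\varnothing$. In both cases we construct compact sets $K=K_0\subset K_1\subset\cdots$ whose interiors exhaust $X$, and admissible maps $f_j$, such that
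\begin{equation}\label{eq:induction}
	\text{$f_{j+1}$ is as close as we wish to $f_j$ on $K_j$},\qquad
	u_\phi\circ f_{j+1}>j\ \text{ on } K_{j+1}\setminus\mathring K_j .
\end{equation}

In the bordered case, suppose that $f_j:\overline X\to V$ satisfies $u_\phi\circ f_j>j$ on $\overline X\setminus\mathring K_j$. Proposition \ref{prop:pushing} gives a map $f_{j+1}$, close to $f_j$ on $K_j$, which satisfies the same inequality and has depth $>j+1$ on $bX$. We take $K_{j+1}$ so large that its depth is $>j+1$ on $\overline X\setminus\mathring K_{j+1}$.

In the second case, exhaust $X$ by smoothly bounded strongly pseudoconvex open sets $D_0\Subset D_1\Subset\cdots$ with $\Oscr(X)$-convex closures, and put $K_{j+1}=\bar D_j$. We choose $D_0\supset K$ so small that $f_0$ is admissible on $\bar D_0$ and has positive depth on $\bar D_0\setminus\mathring K$. Suppose that $f_j:\bar D_j\to V$ has depth $>j$ on $K_{j+1}\setminus\mathring K_j$. By Proposition \ref{prop:pushing} we approximate it on $K_j$ by a map with the same property whose depth is $>j+1+C$ on $bD_j$. By the extension property we approximate this map on $\bar D_j$ by a map $f_{j+1}:\bar D_{j+1}\to V$ of depth $>j+1$ on $K_{j+2}\setminus\mathring K_{j+1}$. This gives \eqref{eq:induction} and completes the step.

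The inequalities in \eqref{eq:induction} are strict and hold on compact sets. If the approximations are close enough, the sequence therefore converges to a map $f:X\to V$ with $u_\phi\circ f>j$ on $K_{j+1}\setminus\mathring K_j$ for all $j$. This is \eqref{eq:goal}. For $V=\R^3$, Cauchy estimates ensure that $f$ is still an immersion. For $V=\C^n$ and the stated dimensions, a small perturbation makes each $f_j$ an immersion or an embedding of $\bar D_j$ (see \cite[Section 8.9]{Fbook}). These properties pass to the limit when the convergence is fast enough.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:C2}]
Assume (a). Then $\phi$ is bendable by Proposition \ref{prop:bendC}, so $\Omega_\phi$ has the bordered approximation property. If $n\ge3$, then $\Omega_\phi$ is Oka by Proposition \ref{prop:Oka}(i), and hence $\phi$ has the extension property. If $n=2$ and $\phi-a\log^+|z|$ is bounded, the extension property follows from Proposition \ref{prop:Oka}(ii). In both cases Lemma \ref{lem:induction} gives (b), together with the statements on immersions and embeddings.

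Clearly (b) implies (c). For $n=2$, the bordered approximation property implies (c) with $X=\D$, since every $f\in\Oscr(\D,\Omega_\phi)$ is the limit of its dilations $\zeta\mapsto f(r\zeta)$ as $r\uparrow1$.

Assume (c). A proper holomorphic map from a Stein manifold has finite fibres. So, by Remmert's theorem, the image of a proper map $X\to\C^n$ is a closed complex hypersurface. By approximating constant maps we see that the closed hypersurfaces $A$ of $\C^n$ which lie in $\Omega_\phi$ have dense union in $\Omega_\phi$. Hence $\{y>\phi\}$ is the interior of the intersection of the pseudoconvex domains $\C^n\setminus A$, and so it is pseudoconvex.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:log}]
The function $\epsilon\log(1+|z|^2)$ is plurisubharmonic and differs from $2\epsilon\log^+|z|$ by a bounded function. So (i) follows from Theorems \ref{th:main} and \ref{th:C2}.

In (ii), for each $\epsilon>0$ there is a constant $C_\epsilon$ with
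\begin{equation}\label{eq:sublog}
	\phi(z,s)\le C_\epsilon+\epsilon\bigl(\log^+|z|+\log^+|s|\bigr).
\end{equation}
On the halfplane $\Re\zeta\ge0$ consider $w(\zeta)=\I(c+\zeta+\sqrt{1+\zeta})$. The function
\[
	m(\zeta)=\Im w(\zeta)-\Re\zeta-\log^+|\Re w(\zeta)|
	\ge c+\tfrac12|1+\zeta|^{1/2}-\log(2|1+\zeta|)
\]
tends to $+\infty$ with $|\zeta|$. Fix $c\in\R$ such that $m>C_1$ everywhere. Given $z_0\in\C^{n-1}$ and $\zeta_0$ with $\Re\zeta_0>0$, choose $\lambda\ge1$ with $|z_0|\le e^{\lambda\Re\zeta_0}$ and set
\[
	F(\zeta)=\bigl(z_0e^{\lambda(\zeta-\zeta_0)},\,w(\zeta)\bigr).
\]
Along $F$ we have $\log^+|z|\le\lambda\Re\zeta$. By \eqref{eq:sublog} with $\epsilon=1$, the map $F$ sends the imaginary axis into $E_\phi$. By \eqref{eq:sublog} with $\epsilon=1/\lambda$, it sends all $\zeta$ of large modulus into $E_\phi$.

Let $A\subset\Omega_\phi$ be a closed hypersurface of $\C^n$, the zero set of an entire function $P$. The functions $P(F+(0,\I t))$, $t\ge0$, have no zeros on the boundary of a large half disc. For large $t$ they have none inside it either. By the argument principle, $P(F(\zeta_0))\ne0$. Thus the slice $A_w=\{z:(z,w)\in A\}$ is empty for all $w$ in a nonempty open set. The function $-\log\dist(z,A_w)$ is plurisubharmonic on the connected pseudoconvex domain $\C^n\setminus A$. It equals $-\infty$ on an open set, and hence everywhere. So each slice $A_w$ is empty or all of $\C^{n-1}$. The last assertion follows since there is no proper holomorphic map $\D\to\C$.
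\end{proof}

\begin{proof}[Proof of Theorem \ref{th:MS}]
Condition (a) implies (b) by Proposition \ref{prop:bendR} and Lemma \ref{lem:induction}. To deduce (c) from (b), approximate a small flat disc around a given point of $\Omega_\phi$. The resulting proper conformal immersion of $\D$ is complete, so it is not flat.

Assume (c). By the halfspace theorem \cite{HM}, $\phi$ is not affine. Suppose that $\M\phi(x_0)<0$. For small $\epsilon,r>0$, the function $\psi=\phi+\epsilon|x-x_0|^2$ satisfies $\M\psi<0$ on the disc $|x-x_0|\le r$. By (c), some proper minimal surface in $\Omega_\phi$ has a point over this disc with $y-\psi\ge-\epsilon r^2$. The set of such points of the surface is compact, and none of them lies over the boundary circle. Hence $y-\psi$ has a local maximum on the surface. Near that point the surface is the graph of a function $v$, and at the point we get $0=\M v\le\M\psi<0$. This contradiction proves (a).

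For the last statement we may assume that $a=1$, after a homothety. Then $\phi$ has the extension property for every open Riemann surface by Proposition \ref{prop:Runge}, and Lemma \ref{lem:induction} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:catenoid}]
If \eqref{eq:threshold} holds, then $\Omega\supset\Omega_\phi$ for $\phi=\frac a2\log(1+r^2)-C$, where $r=|x|$ and $a,C>0$ are suitable constants. For $r>0$ we have
\[
	\M\phi=\frac1r\,\frac{d}{dr}\bigl((r\phi')^{-2}+r^{-2}\bigr)^{-1/2}>0,
\]
because $r\phi'=ar^2/(1+r^2)$ is increasing. The first assertion follows from Theorem \ref{th:MS}, applied with $K$ a closed disc in $X$ and $f_0$ a flat immersion of $K$ into $\Omega_\phi$.

The second assertion is obtained by the barrier argument of Hoffman and Meeks \cite{HM}. Let $S\subset\Omega$ be a connected properly immersed minimal surface, and let $c>\max_{[0,1]}\varphi$. For $0<t<1$ the function $h_t(r)=c+t\,\mathrm{arcosh}(r/t)$ defines a minimal graph over $r\ge1$. If \eqref{eq:threshold} fails, then $h_t>\varphi$ at $r=1$ and at some arbitrarily large radii $r=R$. Suppose that $y-h_t$ is positive somewhere on the part of $S$ over $1\le r\le R$. By properness it has a positive interior maximum there. The strong maximum principle propagates this value to the boundary of the annulus, where $y-h_t<0$, a contradiction. Letting $R\to\infty$ and then $t\to0$ shows that $S\subset\{y\le c\}$. By the halfspace theorem, $S$ is a horizontal plane.
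\end{proof}

\begin{thebibliography}{99}

\bibitem{ADFL}
A.~Alarc\'on, B.~Drinovec Drnov\v sek, F.~Forstneri\v c, and F.~J. L\'opez.
Minimal surfaces in minimally convex domains.
{\em Trans. Amer. Math. Soc.} 371 (2019), 1735--1770.

\bibitem{AF}
A.~Alarc\'on and F.~Forstneri\v c.
The Calabi--Yau problem, null curves, and Bryant surfaces.
{\em Math. Ann.} 363 (2015), 913--951.

\bibitem{AFL}
A.~Alarc\'on, F.~Forstneri\v c, and F.~J. L\'opez.
{\em Minimal surfaces from a complex analytic viewpoint.} Springer, 2021.

\bibitem{AL}
A.~Alarc\'on and F.~J. L\'opez.
Minimal surfaces in $\R^3$ properly projecting into $\R^2$.
{\em J. Differential Geom.} 90 (2012), 351--381.

\bibitem{Bishop}
E.~Bishop. Mappings of partially analytic spaces.
{\em Amer. J. Math.} 83 (1961), 209--242.

\bibitem{CM}
T.~H. Colding and W.~P. Minicozzi II.
Height of minimal surfaces: sharp thresholds. arXiv:2610.23629.

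\bibitem{CK}
P.~Collin and R.~Krust.
Le probl\`eme de Dirichlet pour l'\'equation des surfaces minimales sur des domaines non born\'es.
{\em Bull. Soc. Math. France} 119 (1991), 443--462.

\bibitem{CKMR}
P.~Collin, R.~Kusner, W.~H. Meeks III, and H.~Rosenberg.
The topology, geometry and conformal structure of properly embedded minimal surfaces.
{\em J. Differential Geom.} 67 (2004), 377--393.

\bibitem{Dor}
A.~Dor. Immersions and embeddings in domains of holomorphy.
{\em Trans. Amer. Math. Soc.} 347 (1995), 2813--2849.

\bibitem{DF2010}
B.~Drinovec Drnov\v sek and F.~Forstneri\v c.
Strongly pseudoconvex domains as subvarieties of complex manifolds.
{\em Amer. J. Math.} 132 (2010), 331--360.

\bibitem{DF2023}
B.~Drinovec Drnov\v sek and F.~Forstneri\v c.
Proper holomorphic maps in Euclidean spaces avoiding unbounded convex sets.
{\em J. Geom. Anal.} 33 (2023). arXiv:2301.01268.

\bibitem{Fbook}
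F.~Forstneri\v c.
{\em Stein manifolds and holomorphic mappings.} Second edition, Springer, 2017.

\bibitem{Frecent}
F.~Forstneri\v c. Recent developments on Oka manifolds.
{\em Indag. Math.} 34 (2023), 367--417.

\bibitem{FG}
F.~Forstneri\v c and J.~Globevnik. Proper holomorphic discs in $\C^2$.
{\em Math. Res. Lett.} 8 (2001), 257--274.

\bibitem{FK}
F.~Forstneri\v c and Y.~Kusakabe. Oka tubes in holomorphic line bundles.
{\em Math. Ann.} 391 (2025).

\bibitem{FR}
F.~Forstneri\v c and T.~Ritter. Oka properties of ball complements.
{\em Math. Z.} 277 (2014), 325--338.

\bibitem{FW}
F.~Forstneri\v c and E.~F. Wold. Oka domains in Euclidean spaces.
{\em Int. Math. Res. Not.} (2024), 1801--1824.

\bibitem{GT}
D.~Gilbarg and N.~S. Trudinger.
{\em Elliptic partial differential equations of second order.} Springer, 2001.

\bibitem{Hakim}
M.~Hakim.
Applications holomorphes propres continues de domaines strictement pseudoconvexes de $\C^n$ dans la boule unit\'e de $\C^{n+1}$.
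{\em Duke Math. J.} 60 (1990), 115--133.

\bibitem{HM}
D.~Hoffman and W.~H. Meeks III. The strong halfspace theorem for minimal surfaces.
{\em Invent. Math.} 101 (1990), 373--377.

\bibitem{Kusakabe}
Y.~Kusakabe. Oka properties of complements of holomorphically convex sets.
{\em Ann. of Math.} 199 (2024), 899--917.

\bibitem{LP}
F.~J. L\'opez and J.~P\'erez. Parabolicity and Gauss map of minimal surfaces.
{\em Indiana Univ. Math. J.} 52 (2003), 1017--1026.

\bibitem{Morales}
S.~Morales.
On the existence of a proper minimal surface in $\R^3$ with the conformal type of a disk.
{\em Geom. Funct. Anal.} 13 (2003), 1281--1301.

\bibitem{Narasimhan}
R.~Narasimhan. Imbedding of holomorphically complete complex spaces.
{\em Amer. J. Math.} 82 (1960), 917--934.

\bibitem{Neel}
R.~W. Neel. On parabolicity and area growth of minimal surfaces.
{\em J. Geom. Anal.} 23 (2013), 1173--1188.

\bibitem{Remmert}
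R.~Remmert.
Sur les espaces analytiques holomorphiquement s\'eparables et holomorphiquement convexes.
{\em C. R. Acad. Sci. Paris} 243 (1956), 118--121.

\end{thebibliography}

\end{document}
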